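\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\sltwor{{\rm SL}(2,\RR)}
\newcommand\bad{{\rm Bad}}
\newcommand\thick{{\rm Thick}}
\newcommand\sys{{\rm sys}}
\newcommand\hol{{\rm hol}}
\newcommand\area{{\rm area}}
\newcommand\re{{\rm Re}\,}
\newcommand\im{{\rm Im}\,}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}

\begin{document}

\title[Dimension of bad sets for all translation surfaces]{Dimension of bad sets for all translation surfaces and for the Teichm\"uller flow}
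\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of D. Hensley, the $\epsilon$-badly approximable real numbers have dimension $1-6\epsilon/\pi^2+o(\epsilon)$. We prove the corresponding formula for every translation surface, with no hypothesis on its Veech group or orbit closure. The coefficient is a Siegel-Veech constant and the error term is uniform on the stratum. In every Teichm\"uller disc we also compute, to first order, the dimension of the set of rays which stay in the $\epsilon$-thick part of the moduli space of Riemann surfaces. The endpoints of all $\epsilon$-thick rays form a set of dimension $6g-7-c_{\rm area}\,\epsilon/\pi+o(\epsilon)$ in Thurston's boundary, and the Teichm\"uller flow on the $\epsilon$-thick part has entropy $6g-6-2c_{\rm area}\,\epsilon/\pi+o(\epsilon)$, where $c_{\rm area}$ is the area Siegel-Veech constant of the principal stratum. The proofs rest on the theorems of Eskin, Mirzakhani and Mohammadi, and need no coding and no rate of equidistribution.
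\end{abstract}

\maketitle

\section{Introduction and main statements}

For $\epsilon>0$ let $\bad(\epsilon)$ be the set of real numbers $\alpha$ such that $|\alpha-p/q|\geq\epsilon/q^2$ for all but finitely many rationals $p/q$. Kurzweil \cite{Kurzweil} showed that its Hausdorff codimension is comparable to $\epsilon$, and Hensley \cite{Hensley} found the exact coefficient:
\begin{equation}
\label{EqHensley}
\dim_H\big(\bad(\epsilon)\big)=1-\frac{6}{\pi^2}\cdot\epsilon+o(\epsilon).
\end{equation}
This is a statement about geodesics which avoid a small neighbourhood of the cusp of the modular surface. That surface is both a locally symmetric space and the moduli space of tori, so there are two ways to generalize it. In the first direction, Simmons \cite{Simmons} proved the analogue of Equation~\eqref{EqHensley} for systems of linear forms. Marchese \cite{Marchese} proved it, by transfer operators, for non-uniform Fuchsian lattices having a finite index free subgroup with ideal Ford domain.

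Much less is known in the second direction. Bounded Teichm\"uller rays have full dimension in every Teichm\"uller disc by Kleinbock and Weiss \cite{KW}, and they form an absolute winning set by Chaika, Cheung and Masur \cite{CCM}. Hamenst\"adt \cite{Hamenstadt} showed that in genus $g$ the entropies of compact invariant sets have supremum $6g-6$. For the set $\bad(X,\epsilon)$ of directions on a translation surface $X$ along which the systole is asymptotically at least $\epsilon$, Marchese, Trevi\~no and Weil (Theorem~1.1 in \cite{MTW}) obtained
\begin{equation}
\label{EqMTW}
C^{-1}\frac{\epsilon^2}{|\log\epsilon|}
\leq 1-\dim_H\big(\bad(X,\epsilon)\big)\leq
C\frac{\epsilon^{\beta}}{|\log\epsilon|},
\end{equation}
where $\beta=1$ for Veech surfaces, while for general surfaces $\beta$ tends to zero with the genus. They asked whether the exponent $2$ can be reached, at least for Veech surfaces. The theorem in \cite{Marchese} gives the order $\epsilon^2$ when the Veech group is a lattice of the kind above, with a coefficient expressed by eigenfunctions of a transfer operator. For a general surface, to our knowledge, the order of magnitude of the codimension was not known.

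We prove Hensley's formula for every translation surface and identify its coefficient. We then prove it for the thick part of the moduli space of Riemann surfaces, where the mapping class group takes the place of the modular group.

\subsection{Notation}

The group $\sltwor$ acts on every stratum $\cH$ of translation surfaces of area one, and on the moduli space $\cQ_g$ of holomorphic quadratic differentials of area one and genus $g\geq2$. Set
$$
a_t:=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s:=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
r_\theta:=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
$$
We write $\sys(\cdot)$ for the length of the shortest saddle connection. The sets $\{\sys\geq\rho\}$ are compact in each stratum. For $q\in\cQ_g$ we write $\ell(q)$ for the length of the shortest closed geodesic in the hyperbolic metric of the underlying Riemann surface.

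To $X\in\cH$ we attach two discrete subsets of $\RR^2\setminus\{0\}$.
\begin{itemize}
\item For each direction of saddle connections, $V^{sc}(X)$ contains the two vectors $\pm\hol(\gamma)$, where $\gamma$ is a shortest saddle connection in that direction.
\item For each direction of cylinders, $V^{cyl}(X)$ contains the two vectors $\pm\hol(C)/\sqrt{\area(C)}$, where $C$ is a cylinder of largest modulus in that direction. For such a vector $v$, the modulus of $C$ is $|v|^{-2}$.
\end{itemize}
Either choice $V$ satisfies $V(AX)=AV(X)$ for $A\in\sltwor$. By \cite{EMi,EMM} the orbit closure $\cM$ of $X$ is the support of a canonical ergodic invariant probability measure $\nu_\cM$. The \emph{Siegel-Veech constant} $c(\cM)>0$ of $V$ is defined, as in \cite{Veech}, by
\begin{equation}
\label{EqSiegelVeech}
\int_\cM\widehat f\,d\nu_\cM=2c(\cM)\int_{\RR^2}f
\qquad\text{ where }\qquad
\widehat f(X):=\sum_{v\in V(X)}f(v).
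\end{equation}
Thus the mean number of pairs $\pm v$ with $|v|\leq R$ is $c(\cM)\cdot\pi R^2$. Denote the two constants of the orbit closure of $X$ by $c^{sc}(X)$ and $c^{cyl}(X)$.

For $q\in\cQ_g$ let $X(q)$ be the translation surface given by a square root of $q$ if there is one, and otherwise the orientation double cover of $q$, rescaled to area one. Set $c^{cyl}(q):=c^{cyl}(X(q))$.

\subsection{Main statements}

For $X\in\cH$ and $q\in\cQ_g$ define
\begin{align*}
\bad(X,\epsilon)&:=\Big\{\theta:\ \liminf_{t\to+\infty}\sys(a_tr_\theta X)\geq\epsilon\Big\},\\
\thick(q,\epsilon)&:=\Big\{\theta:\ \liminf_{t\to+\infty}\ell(a_tr_\theta q)\geq\epsilon\Big\}.
\end{align*}

\begin{theorem}
\label{ThmFlat}
For every translation surface $X\in\cH$ we have
$$
\dim_H\big(\bad(X,\epsilon)\big)=1-c^{sc}(X)\cdot\epsilon^2+o(\epsilon^2).
$$
The error term is uniform in $X\in\cH$, and $c^{sc}(X)$ lies between two positive constants depending only on $\cH$.
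\end{theorem}

In particular the codimension in Equation~\eqref{EqMTW} has order exactly $\epsilon^2$ on all surfaces. For a torus with a marked point $c^{sc}=3/\pi^2$, and the systole bound $\epsilon$ corresponds to the approximation constant $\epsilon^2/2$, so the formula becomes Equation~\eqref{EqHensley}.

\begin{theorem}
\label{ThmDisc}
For every $q\in\cQ_g$ we have
$$
\dim_H\big(\thick(q,\epsilon)\big)=1-\frac{c^{cyl}(q)}{\pi}\cdot\epsilon+o(\epsilon).
$$
The error term is uniform in $q\in\cQ_g$, and $c^{cyl}(q)$ lies between two positive constants depending only on $g$.
\end{theorem}

The third statement concerns the whole space $\cQ_g$, which has dimension $12g-13$. Set
\begin{align*}
\thick_g(\epsilon)&:=\Big\{q\in\cQ_g:\ \liminf_{t\to+\infty}\ell(a_tq)\geq\epsilon\Big\},\\
\cK_g(\epsilon)&:=\big\{q\in\cQ_g:\ \ell(a_tq)\geq\epsilon\text{ for all }t\in\RR\big\}.
\end{align*}
Let $\bad_g(\epsilon)$ be the set of projective classes of vertical foliations of marked differentials over $\thick_g(\epsilon)$. It lies in Thurston's sphere of projective measured foliations, which has dimension $6g-7$, and we measure it in train track charts. Let $c_{\rm area}$ be the area Siegel-Veech constant of the principal stratum of $\cQ_g$. By definition, the total area of the cylinders of circumference at most $R$ has Masur-Veech mean $c_{\rm area}\cdot\pi R^2$.

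\begin{theorem}
\label{ThmModuli}
Set $\Theta_g:=c_{\rm area}/\pi$. For every $g\geq2$ we have
\begin{align}
\label{EqDimModuli}
\dim_H\big(\thick_g(\epsilon)\big)&=12g-13-\Theta_g\cdot\epsilon+o(\epsilon),\\
\label{EqDimBoundary}
\dim_H\big(\bad_g(\epsilon)\big)&=6g-7-\Theta_g\cdot\epsilon+o(\epsilon),\\
\label{EqEntropy}
h_{top}\big(a_1|_{\cK_g(\epsilon)}\big)&=6g-6-2\Theta_g\cdot\epsilon+o(\epsilon).
\end{align}
\end{theorem}

\begin{remark}
Let $\lambda_1^+,\dots,\lambda_g^+$ be the top Lyapunov exponents of the Hodge bundle over the principal stratum. The formula of Eskin, Kontsevich and Zorich (Theorem~2 in \cite{EKZ}) gives
$$
\Theta_g=\frac{3}{\pi^3}\Big(\lambda_1^++\dots+\lambda_g^+-\frac{5(g-1)}{18}\Big).
$$
So the dimension of the set of thick geodesics determines the sum of the exponents. The constants $c_{\rm area}$ are computed by the formulas in \cite{Goujard}, and $\Theta_g\to1/(4\pi)$ as $g\to\infty$ by \cite{Aggarwal}. Siegel-Veech constants were linked to the cusp excursions of typical geodesics by Gadre \cite{Gadre}.
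\end{remark}

\begin{remark}
Our error terms are not effective, and we do not obtain the second order term which Hensley found for continued fractions with bounded entries. Fuchsian lattices which are not Veech groups are not treated here.
\end{remark}

\subsection{Farey fractions and strategy of the proof}

In the classical case, remove from $[0,1]$ the interval of radius $\epsilon/q^2$ around each reduced fraction with $q\leq e^T$. These \emph{holes} have total length about $(12/\pi^2)\epsilon T$. If they hardly overlap, and if the same proportion is removed again inside each surviving interval of length $e^{-2T}$, the limit set has codimension about $(12/\pi^2)\epsilon T/(2T)$. This is Equation~\eqref{EqHensley}. Trees of this kind are the basis of \cite{Simmons}.

On a translation surface there are three difficulties. First, the targets shrink with $\epsilon$, while the equidistribution theorem of \cite{EMM} concerns a fixed test function. But a saddle connection which will become very short can be counted earlier, when its length is of order one. The total length of the holes is then $\epsilon$ times an ergodic integral of a function independent of $\epsilon$. We take $T$ close to $\tau/\epsilon$ for a small constant $\tau$, so that equidistribution without a rate is enough.

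Second, non-parallel saddle connections can be short at the same time, so holes are not separated as Farey fractions are. We select a subfamily which has almost all of the total length and very little overlap.

Third, the surviving directions form a null set, whose geodesics might stay near a smaller orbit closure with a different constant. We count intervals with a weight given by the height functions of \cite{EMM}, and this makes the estimate for one block iterate. The use of height functions in covering arguments comes from \cite{KKLM} and, for translation surfaces, from \cite{AAEKMU}.

\subsection*{Contents of this paper}

In \S~\ref{SecBackground} we state the results that we use and adapt them to the sets $V(X)$. In \S~\ref{SecCylinders} we compare flat cylinders with short hyperbolic geodesics. In \S~\ref{SecMain} we state Theorem~\ref{ThmTechnical} and deduce Theorems~\ref{ThmFlat} and~\ref{ThmDisc} from it. In \S~\ref{SecBlock} we measure the holes in one block, and in \S~\ref{SecIteration} we iterate this estimate to prove Theorem~\ref{ThmTechnical}. Theorem~\ref{ThmModuli} is proved in \S~\ref{SecModuli}, and its constant is identified in \S~\ref{AppConstant}.

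\section{Background}
\label{SecBackground}

The letter $V$ stands for $V^{sc}$ or $V^{cyl}$. Both sets are non-empty, the second by \cite{Masur}. Set
$$
\delta(X):=\min_{v\in V(X)}|v|^2.
$$
Thus $\delta=\sys^2$ in the first case, and $1/\delta$ is the largest modulus of a cylinder in the second. Every $v\in V(X)$ is parallel to a saddle connection of length at most $|v|$. In particular $|v|\geq\sys(X)$. The Lebesgue measure of $E\subset\RR$ is denoted $|E|$.

\subsection{Orbit closures}
\label{SecFacts}

By \cite{EMi,EMM}, orbit closures in $\cH$ are the \emph{affine invariant submanifolds} $\cM$. In period coordinates the cone over $\cM$ is locally a finite union of complex linear subspaces of the same dimension, on which $\nu_\cM$ comes from Lebesgue measure. Every ergodic $\sltwor$-invariant probability measure is some $\nu_\cM$. We call \emph{exceptional set} in $\cM$ a finite, possibly empty, union $\cN$ of affine invariant submanifolds properly contained in $\cM$. It is closed, invariant and $\nu_\cM$-null, and its members have smaller dimension than $\cM$. We use four facts.

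\begin{enumerate}
\item[(F1)] (Theorem~5.1 and Lemma~5.5 in \cite{EMa}.) For every $R$, the number of saddle connections of length at most $R$ on $X\in\cH$ is at most $C_R\cdot\sys(X)^{-9/8}$. The function $\sys^{-5/4}$ is $\nu_\cM$-integrable.

\item[(F2)] (Proposition~1.1 in \cite{Dozier}.) There are a constant $b_0$ and a function $\alpha$, bounded on compact subsets of $\cH$, such that for $t>0$
$$
\int_0^{2\pi}\sys(a_tr_\theta X)^{-5/4}d\theta\leq e^{-t/2}\alpha(X)+b_0.
$$

\item[(F3)] (Theorem~2.11 in \cite{EMM}.) For $\varphi\in C_c(\cH)$ and $\eta>0$ there is an exceptional set $\cN\subset\cM$ such that, for every compact $K\subset\cM\setminus\cN$ and all $T$ big enough,
\begin{equation}
\label{EqEquidistribution}
\sup_{X\in K}\bigg|\frac1T\int_0^T\!\!\int_0^1\varphi(a_tu_sX)\,ds\,dt-\int\varphi\,d\nu_\cM\bigg|\leq\eta.
\end{equation}

\item[(F4)] (Proposition~2.13 in \cite{EMM}.) For every affine invariant submanifold $\cN$, and for $\cN=\emptyset$, there is $F_\cN:\cH\to[1,\infty]$, finite exactly off $\cN$, whose sublevel sets have compact closure in $\cH\setminus\cN$. We have $F_\cN(AX)\leq C\cdot F_\cN(X)$ uniformly for $A$ in a compact subset of $\sltwor$. There is $b_1$ such that, for every $\kappa>0$ and all $t$ big enough,
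$$
\int_0^{2\pi}F_\cN(a_tr_\theta X)\,d\theta\leq\kappa F_\cN(X)+b_1
\quad\text{ for all }X\in\cH\setminus\cN.
$$
\end{enumerate}

By (F1), $f\mapsto\int\widehat f\,d\nu_\cM$ is a Radon measure on $\RR^2\setminus\{0\}$. It is invariant and non-zero, which justifies Equation~\eqref{EqSiegelVeech}.

\subsection{Directions and horocycles}
\label{SecHorocycles}

For $|\theta|<\pi/2$ and $s=-\tan\theta$ we have
\begin{equation}
\label{EqRotation}
a_tr_\theta=\begin{pmatrix}1&0\\e^{-2t}\tan\theta&1\end{pmatrix}a_{t+\log\cos\theta}\,u_s.
\end{equation}
The first factor tends to the identity. Recall also Wolpert's inequality \cite{Wolpert}: at Teichm\"uller distance $r$, hyperbolic lengths differ by a factor at most $e^{2r}$. Hence $\sys$ and $\ell$ have the same lower limits along $a_tr_\theta$ as along $a_tu_s$, and we may compute dimensions in the parameter $s$. Equation~\eqref{EqRotation} also shows that (F2) and (F4) hold for the arcs $\{a_tu_sX:0\leq s\leq1\}$, up to a constant factor.

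For an interval $J=[r,r+e^{-2T}]$ set $X_J:=a_Tu_rX$. Then
\begin{equation}
\label{EqRenormalization}
a_{T+t}u_sX=a_tu_{s'}X_J
\qquad\text{ where }\qquad
s':=e^{2T}(s-r),
\end{equation}
and $s\mapsto s'$ maps $J$ onto $[0,1]$.

\subsection{Continuity and equidistribution}

The set $V(X)$ jumps when parallel saddle connections cease to be parallel. This happens only on a null set.

\begin{lemma}
\label{LemContinuity}
For $\nu_\cM$-almost every $X$, if $X_n\to X$ in $\cM$ then the counting measures of $V(X_n)$ converge vaguely to that of $V(X)$. In particular $\widehat f$ is almost everywhere continuous on $\cM$ for $f\in C_c(\RR^2)$.
\end{lemma}

\begin{proof}
In a period chart, almost every $X$ lies on only one of the linear sheets of $\cM$. The ratio of the periods of two integral relative homology classes is a meromorphic function on the sheet. If it is not constant, it is real only on a null set. There are countably many pairs of classes. So for almost every $X$, classes with non-zero parallel holonomies on $X$ keep a constant real ratio near $X$ in $\cM$. Fix such an $X$.

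Every saddle connection of $X$ persists on $X_n$ for large $n$, with converging holonomy. Conversely, take saddle connections $\gamma_n$ on $X_n$ of bounded length. Along a subsequence they converge, and are homologous, to a concatenation of parallel and equally oriented saddle connections of $X$. These pieces remain parallel on $X_n$, so $\gamma_n$ is parallel to each of them and at least as long. Hence, in a bounded region, the vectors of $V^{sc}(X_n)$ are for large $n$ the continuations of those of $V^{sc}(X)$, one for each.

Cylinders of $X$ persist too, with converging holonomy and area, and parallel ones remain parallel. A cylinder giving a vector of $V^{cyl}(X_n)$ of norm at most $R$ has circumference at most $R$ and height at least $\sys(X_n)/R^2$. Along a subsequence, such cylinders are the continuations of one cylinder of $X$. The statement for $V^{cyl}$ follows.
\end{proof}

\begin{lemma}
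\label{LemEquidistribution}
The conclusion of {\rm(F3)} holds for $\varphi=\chi\widehat f$, where $f\in C_c(\RR^2)$ is non-negative and $\chi:\cM\to[0,1]$ is continuous.
\end{lemma}

\begin{proof}
Let $\psi\in C_c(\cH)$ have values in $[0,1]$ and equal $1$ on $\{\sys\geq\rho\}$. By (F1),
$$
0\leq(1-\psi)\varphi\leq C\rho^{1/8}\cdot\sys^{-5/4}.
$$
By (F2), for $X$ in a compact set $K$ and $T$ big enough, the average of $\sys^{-5/4}$ as in Equation~\eqref{EqEquidistribution} is bounded by a constant independent of $K$. So we can fix $\rho$, independently of $K$, such that both the integral of $(1-\psi)\varphi$ and its averages for large $T$ are at most $\eta/4$. The function $\psi\varphi$ is bounded, compactly supported and almost everywhere continuous. Thus on $\cM$ it lies between two functions of $C_c(\cH)$ whose integrals differ by at most $\eta/4$. Apply (F3) to these two functions with error $\eta/4$.
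\end{proof}

\begin{lemma}
\label{LemHeight}
For every exceptional set $\cN\subset\cM$ there are $b>0$ and a function $F:\cM\setminus\cN\to[1,\infty)$, whose sublevel sets have compact closure in $\cM\setminus\cN$, with the following property. For every $\kappa>0$, every integer $m$ big enough and all $X\in\cM\setminus\cN$,
\begin{equation}
\label{EqHeight}
\frac1m\sum_JF(X_J)\leq\kappa F(X)+b,
\end{equation}
where $J$ runs over the $m$ intervals $[j/m,(j+1)/m]\subset[0,1]$. Moreover $\int F\,d\nu_\cM\leq b$.
\end{lemma}

\begin{proof}
Let $F$ be the sum of $F_\emptyset$ and of the functions in (F4) for the members of $\cN$. Write $m=e^{2T}$. For $s\in J$ Equation~\eqref{EqRenormalization} gives $F(X_J)\leq C\cdot F(a_Tu_sX)$, so Equation~\eqref{EqHeight} follows from (F4). By invariance of $\nu_\cM$, for every $L$ and $\kappa$ we get
$$
\int\min(F,L)\,d\nu_\cM\leq\int\min(\kappa F+b,L)\,d\nu_\cM.
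$$
Let $\kappa\to0$ and then $L\to\infty$.
\end{proof}

\section{Flat cylinders and short hyperbolic geodesics}
\label{SecCylinders}

In this section $V=V^{cyl}$. If $q$ is not a square, every cylinder of $q$ lifts to two isometric cylinders of the double cover, and all cylinders of the cover arise in this way. The vector $\hol(C)/\sqrt{\area(C)}$ does not change under rescaling. So $V^{cyl}(X(q))$ can be read on $q$, and $M(q):=1/\delta(X(q))$ is the largest modulus of a flat cylinder of $q$. Also $\sys(q)\geq\sys(X(q))$.

Up to multiplicative constants the next estimate goes back to Minsky \cite{Minsky}. We need the exact leading coefficient, so we give a proof.

\begin{lemma}
\label{LemCollar}
There is an absolute constant $C_0$ such that for every $q\in\cQ_g$
$$
M(q)\leq\frac{\pi}{\ell(q)}\leq M(q)+C_0\Big(1+\log^+\frac{1}{\sys(q)}\Big).
$$
\end{lemma}

\begin{proof}
A cylinder lifts to the annular cover of its core curve, and this cover has modulus at most $\pi/\ell(q)$. This gives the first inequality.

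Write $\rho:=\sys(q)$ and $H:=\pi/\ell(q)-1$. Let $D\geq2$ be minimal with $6e^{-2\pi(D-1)}\leq\rho^2/10$. It is enough to show $M(q)\geq H-2D-2$, so assume that this number is positive. The standard collar of a geodesic of length $\ell$ has modulus $\big(\pi-2\arcsin\tanh(\ell/2)\big)/\ell\geq\pi/\ell-1$. Hence the surface contains an essential annulus $\{0<\im w<H\}/\ZZ$. There $q=\phi(w)dw^2$, with $\phi$ holomorphic and $1$-periodic.

Since $q$ has area one, the mean value inequality on discs of radius $1/2$ gives $|\phi|\leq2$ for $1\leq\im w\leq H-1$. Expand $\phi=\sum\phi_ne^{2\pi inw}$ and estimate the coefficients on the lines $\im w=1$ and $\im w=H-1$. On the strip $\Sigma:=\{D\leq\im w\leq H-D\}$ we get
$$
|\phi-\phi_0|\leq4\sum_{n\geq1}e^{-2\pi n(D-1)}\leq\frac{\rho^2}{10}.
$$
A horizontal circle in $\Sigma/\ZZ$ is essential, so its flat length is at least $\rho$. Thus $|\phi|\geq\rho^2$ somewhere on it. Therefore $|\phi_0|\geq9\rho^2/10$, and $|\phi/\phi_0-1|\leq1/9$ on $\Sigma$.

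The principal square root $\psi:=\sqrt{\phi/\phi_0}$ is periodic with $|\psi-1|\leq1/9$. If $\psi_0$ is its constant Fourier coefficient, then $|\psi/\psi_0-1|\leq1/4$. Let $p$ be the periodic primitive of $\psi/\psi_0-1$ with zero mean on horizontal circles. Then $|p'|\leq1/4$ and $|p|\leq1/4$. So $\zeta(w):=w+p(w)$ is injective on $\Sigma$, commutes with $w\mapsto w+1$, and its image contains $\{D+1<\im\zeta<H-D-1\}$. Since $q=\phi_0\psi_0^2\,d\zeta^2$, this strip gives a flat cylinder of modulus $H-2D-2$.
\end{proof}

\section{Proof of Main Theorems~\ref{ThmFlat} and~\ref{ThmDisc}}
\label{SecMain}

The three main theorems follow from Theorem~\ref{ThmTechnical} below, which is proved in \S~\ref{SecBlock} and \S~\ref{SecIteration}. Fix $\cM$ and $V$, write $\nu:=\nu_\cM$ and $c:=c(\cM)$, and set
$$
\cL(\epsilon,\eta):=\big\{X\in\cM:\ \delta(X)\geq\epsilon\text{ and }\sys(X)\geq e^{-\eta/\epsilon}\big\}.
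$$

\begin{theorem}
\label{ThmTechnical}
For every $\eta>0$ there are an exceptional set $\cN\subset\cM$ and $\epsilon_0>0$ such that the following holds for $0<\epsilon<\epsilon_0$.
\begin{enumerate}
\item For every $X\in\cM\setminus\cN$ we have
\begin{align*}
\dim_H\{s:\ \delta(a_tu_sX)\geq\epsilon\text{ for all large }t\}&\leq1-(c-\eta)\epsilon,\\
\dim_H\{s:\ a_tu_sX\in\cL(\epsilon,\eta)\text{ for all large }t\}&\geq1-(c+\eta)\epsilon.
\end{align*}
\item There is $C>1$, which may depend on $\epsilon$ and $\eta$, such that for all $T\geq0$
\begin{align*}
\nu\{X:\ \delta(a_tX)\geq\epsilon\text{ for }0\leq t\leq T\}&\leq Ce^{-2(c-\eta)\epsilon T},\\
\nu\{X:\ a_tX\in\cL(\epsilon,\eta)\text{ for }0\leq t\leq T\}&\geq C^{-1}e^{-2(c+\eta)\epsilon T}.
\end{align*}
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{ThmFlat}]
Take $V=V^{sc}$ and set $\Delta(X,\epsilon):=\epsilon^{-2}\big(1-\dim_H\bad(X,\epsilon)\big)$. The condition $\liminf\sys\geq\epsilon$ holds if eventually $\delta\geq\epsilon^2$, and it implies that eventually $\delta\geq\epsilon'$ for each $\epsilon'<\epsilon^2$. By \S~\ref{SecHorocycles} and Part (1) of Theorem~\ref{ThmTechnical}, for every $\cM$ and $\eta$ there are $\cN$ and $\epsilon_1$ with
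\begin{equation}
\label{EqDelta}
|\Delta(X,\epsilon)-c(\cM)|\leq\eta
\qquad\text{ for }X\in\cM\setminus\cN\text{ and }\epsilon<\epsilon_1.
\end{equation}
A surface lies in no exceptional set of its own orbit closure. Hence $\Delta(X,\epsilon)\to c^{sc}(X)$ for every $X$.

We show by induction on $\dim\cM$ that the convergence is uniform on $\cM$. Letting $\epsilon\to0$ in Equation~\eqref{EqDelta} gives $|c^{sc}(X)-c(\cM)|\leq\eta$ on $\cM\setminus\cN$. So $|\Delta(X,\epsilon)-c^{sc}(X)|\leq2\eta$ on this set for $\epsilon<\epsilon_1$. The inductive hypothesis applies to the finitely many members of $\cN$. The same induction, with $\eta=c(\cM)/2$, bounds $c^{sc}(X)$ away from $0$ and $\infty$ on $\cM$. Finally, $\cH$ has finitely many components, and each is an affine invariant submanifold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmDisc}]
Take $V=V^{cyl}$, fix $\eta>0$ and set $\epsilon':=(1+2C_0\eta)\epsilon/\pi$. For $\epsilon'\leq\eta$ and $X(q)\in\cM$, Lemma~\ref{LemCollar} gives
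\begin{equation}
\label{EqSandwich}
X(q)\in\cL(\epsilon',\eta)
\quad\Rightarrow\quad
\ell(q)\geq\epsilon
\quad\Rightarrow\quad
\delta(X(q))\geq\epsilon/\pi.
\end{equation}
Since $\eta$ is arbitrary, Part (1) of Theorem~\ref{ThmTechnical} yields Equation~\eqref{EqDelta} for the quantity $\pi\epsilon^{-1}\big(1-\dim_H\thick(q,\epsilon)\big)$ and all $q$ with $X(q)\in\cM\setminus\cN$. We conclude as above, because the surfaces $X(q)$ with $q\in\cQ_g$ lie in finitely many strata.
\end{proof}

\section{Measure of the holes in one block}
\label{SecBlock}

For $X\in\cM$, $0<\epsilon<1$ and $T\geq0$ define the set of survivors
$$
S(X,\epsilon,T):=\{s\in[0,1]:\ \delta(a_tu_sX)\geq\epsilon\text{ for }0\leq t\leq T\}.
$$
In this section and the next, the constants implied by $O(\cdot)$ depend only on $c$.

\begin{proposition}
\label{PropBlock}
For every $\eta>0$ there are an exceptional set $\cN\subset\cM$ and $0<\tau<\eta$ with the following property. For every compact $K\subset\cM\setminus\cN$ and every $\epsilon$ small enough, if $X\in K$ and $\tau/2\leq\epsilon T\leq2\tau$ then
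$$
2(c-\eta)\epsilon T\leq1-|S(X,\epsilon,T)|\leq2(c+\eta)\epsilon T.
$$
\end{proposition}

It is essential that $\tau$ does not depend on $K$. It suffices to take $\eta<1/10$ and to prove the inequalities with $O(\eta)$ in place of $\eta$.

\subsection{Holes}

For $v=(x,y)$ with $y>0$ write $y_v:=y$ and $\sigma_v:=-x/y$, so that
\begin{equation}
\label{EqVector}
a_tu_sv=\big(e^ty_v(s-\sigma_v),\,e^{-t}y_v\big).
\end{equation}
The \emph{hole} $I_v$ is the open interval with center $\sigma_v$ and length $\epsilon/y_v^2$.

\begin{lemma}
\label{LemHoles}
The following holds.
\begin{enumerate}
\item If $v\in V(X)$ and $1\leq y_v\leq\sqrt{\epsilon/2}\cdot e^T$, then $I_v$ is disjoint from $S(X,\epsilon,T)$.
\item If $\sqrt\epsilon\leq\sys(X)/3$, then every $s\in[0,1]\setminus S(X,\epsilon,T)$ lies in a hole $I_v$, where $v\in V(X)$ satisfies $|v|/3\leq y_v\leq e^T$.
\end{enumerate}
\end{lemma}

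\begin{proof}
For Part (1), define $t\in[0,T]$ by $e^{2t}=2y_v^2/\epsilon$. For $s\in I_v$ Equation~\eqref{EqVector} gives $|a_tu_sv|^2<\epsilon/2+\epsilon/2$.

For Part (2), take $t\in[0,T]$ and $v=(x,y)\in V(X)$ with $y\geq0$ and $|a_tu_sv|^2<\epsilon$. Then $y\leq e^T$ and $|x+sy|<\sqrt\epsilon$, so that $|v|\leq2y+\sqrt\epsilon\leq2y+|v|/3$. Hence $y\geq|v|/3$. Finally $2y^2|s-\sigma_v|\leq|a_tu_sv|^2<\epsilon$.
\end{proof}

We count holes by an unfolding identity of the type used in \cite{EMa}. Fix a continuous $f\geq0$ supported in $[-1,1]\times[1,2]$ with $\int f=1$, so that $\int\widehat f\,d\nu=2c$. The map $(s,t)\mapsto a_tu_sv$ is a diffeomorphism onto the upper half-plane with Jacobian $y_v^2$. Therefore
\begin{equation}
\label{EqUnfolding}
|I_v|=\epsilon\iint_{\RR^2}f(a_tu_sv)\,ds\,dt.
\end{equation}
Moreover
\begin{equation}
\label{EqSupport}
f(a_tu_sv)>0
\quad\Rightarrow\quad
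y_v/2\leq e^t\leq y_v\quad\text{ and }\quad|s-\sigma_v|\leq2/y_v^2.
\end{equation}

\subsection{Choice of the constants}

Choose $\rho>0$ such that the integral of $\widehat f$ over $\{\sys>\rho\}$ exceeds $2c-\eta$. By (F1) there is $B\geq1$ such that $V(Z)$ has at most $B$ vectors of norm at most $13$ whenever $\sys(Z)>\rho$. Choose $R\geq2$ and $0<\tau<\eta$ with
\begin{equation}
\label{EqConstants}
B/R^2\leq\eta\qquad\text{ and }\qquad B\tau\leq\eta.
\end{equation}

For $\beta>0$ consider the set of $Z\in\cM$ such that $\sys(Z)>\rho$ and $|\det(v,w)|>\beta$ for all non-collinear $v,w\in V(Z)$ of norm at most $4R$. Let $\Omega_\beta$ be its interior in $\cM$. Every $Z$ with $\sys(Z)>\rho$ which satisfies Lemma~\ref{LemContinuity} lies in some $\Omega_\beta$. Otherwise there would be $Z_n\to Z$ and non-collinear $v_n,w_n\in V(Z_n)$ converging to collinear vectors $v,w\in V(Z)$. Then $w=\pm v$, and $V(Z_n)$ would have two distinct points tending to $v$, against Lemma~\ref{LemContinuity}.

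The sets $\Omega_\beta$ increase as $\beta\to0$. So we can fix $\beta$ and a continuous $\chi:\cM\to[0,1]$, with compact support in $\Omega_\beta$, such that
$$
\int\chi\widehat f\,d\nu>2c-\eta.
$$
Let $\cN$ be the union of the exceptional sets that Lemma~\ref{LemEquidistribution} gives for $\widehat f$ and for $\chi\widehat f$, with error $\eta$. Fix a compact $K\subset\cM\setminus\cN$, and take $X\in K$ and $\tau/2\leq\epsilon T\leq2\tau$. Observe that $T\to\infty$ as $\epsilon\to0$. All smallness conditions on $\epsilon$ below are uniform in such $X$ and $T$.

\subsection{Upper bound}

Fix $Y\geq2$ with $6/Y^2\leq\eta\tau$. Split the holes in Part (2) of Lemma~\ref{LemHoles} into three families.

If $y_v\leq Y$, then $|v|\leq3Y$ and $y_v\geq\sys(X)/3$. The number of such $v$ is bounded on $K$, so these holes have total length at most $\eta\tau$ for small $\epsilon$.

If $y_v>Y$ and $\sigma_v\notin[2/y_v^2,1-2/y_v^2]$, then $I_v\cap[0,1]$ is within distance $3/Y^2$ of $\{0,1\}$. These holes cover a subset of $[0,1]$ of measure at most $\eta\tau$.

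For the remaining $v$, Equation~\eqref{EqSupport} shows that the integrand in Equation~\eqref{EqUnfolding} vanishes outside $[0,1]\times[0,T]$. Their total length is thus at most
$$
\epsilon\int_0^T\!\!\int_0^1\widehat f(a_tu_sX)\,ds\,dt\leq(2c+\eta)\epsilon T.
$$
Since $\tau\leq2\epsilon T$, we obtain $1-|S(X,\epsilon,T)|\leq(2c+5\eta)\epsilon T$.

\subsection{Lower bound}

Set $D:=\log(1/\epsilon)$. Call $v\in V(X)$ \emph{good} if there is a pair $(s,t)\in[0,1]\times[D,T-D]$, called a \emph{witness}, such that $f(a_tu_sv)>0$ and $a_tu_sX\in\Omega_\beta$. By Equation~\eqref{EqSupport}, a good vector satisfies
$$
1/\epsilon\leq y_v\leq2\epsilon e^T
\qquad\text{ and }\qquad
I_v\subset[-3\epsilon^2,1+3\epsilon^2].
$$
So there are finitely many good vectors, and for $\epsilon\leq1/8$ their holes miss $S(X,\epsilon,T)$, by Lemma~\ref{LemHoles}. The function $\chi\widehat f$ is bounded and $D/T\to0$. Hence for small $\epsilon$ Equation~\eqref{EqUnfolding} gives
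\begin{equation}
\label{EqGoodLength}
\sum_{v\text{ good}}|I_v|\geq\epsilon\int_D^{T-D}\!\!\int_0^1(\chi\widehat f)(a_tu_sX)\,ds\,dt\geq(2c-3\eta)\epsilon T.
\end{equation}

Fix a good $v$. Let $E(v)$ be the set of good $w\neq v$ with $y_w\geq y_v$ and $I_w\cap I_v\neq\emptyset$. Any such $w$ satisfies $|\sigma_w-\sigma_v|<\epsilon/y_v^2$. We bound the total length of these holes in three steps.

\smallskip
\emph{Step (1).} If $\epsilon R<\beta$, then $y_w>Ry_v$ for all $w\in E(v)$. Suppose instead $y_w\leq Ry_v$, and let $(s,t)$ be a witness for $v$. Then $|s-\sigma_w|\leq3/y_v^2$, so the coordinates of $a_tu_sw$ are bounded by $3R$ and $2R$. Thus $a_tu_sv$ and $a_tu_sw$ have norm at most $4R$. They are not collinear, because $V(X)$ has at most one vector on each ray. Their determinant has absolute value $y_vy_w|\sigma_v-\sigma_w|<\epsilon R<\beta$. This contradicts $a_tu_sX\in\Omega_\beta$.

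\smallskip
\emph{Step (2).} For any $Y>0$ and any interval $J$ of length $Y^{-2}$, there are at most $B$ good vectors $w$ with $Y\leq y_w<2Y$ and $\sigma_w\in J$. Indeed, let $(s,t)$ be a witness for one of them. Then $Y/2\leq e^t\leq2Y$, and all of them satisfy $|s-\sigma_w|\leq3/Y^2$. So the coordinates of $a_tu_sw$ are bounded by $12$ and $4$, while $\sys(a_tu_sX)>\rho$.

\smallskip
\emph{Step (3).} Apply Step (2) with $Y=Y_k:=2^kRy_v$ for $k\geq0$. At most $2T$ values of $k$ are needed to exhaust $E(v)$. By Equation~\eqref{EqConstants},
$$
\sum_{w\in E(v)}|I_w|
\leq\sum_kB\Big(1+\frac{2\epsilon Y_k^2}{y_v^2}\Big)\frac{\epsilon}{Y_k^2}
\leq\Big(\frac{2B}{R^2}+4B\epsilon T\Big)\frac{\epsilon}{y_v^2}
\leq10\eta\,|I_v|.
$$

The measure of a finite union is at least the sum of the measures minus the sum over all pairwise intersections. So Step (3) and Equation~\eqref{EqGoodLength} give
$$
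1-|S(X,\epsilon,T)|\geq(1-10\eta)(2c-3\eta)\epsilon T-6\epsilon^2\geq\big(2c-O(\eta)\big)\epsilon T
$$
for small $\epsilon$. Proposition~\ref{PropBlock} is proved. \qed

\section{Iteration of blocks: proof of Theorem~\ref{ThmTechnical}}
\label{SecIteration}

We may assume $\eta<1/10$ and $8c\eta<1$. The set $\cL(\epsilon,\eta)$ shrinks with $\eta$, so it is enough to prove the Theorem with $c\pm O(\eta)$ in place of $c\pm\eta$.

Take $\cN$ and $\tau$ from Proposition~\ref{PropBlock}, then $F$ and $b$ from Lemma~\ref{LemHeight}. Set
$$
\Phi:=\frac{\eta\tau}{2b}\cdot F,
$$
and let $K\subset\cM\setminus\cN$ be the closure of $\{\Phi\leq1\}$. This compact set does not depend on $\epsilon$. For small $\epsilon$ define
$$
m:=\lceil e^{2\tau/\epsilon}\rceil
\qquad\text{ and }\qquad
T:=\tfrac12\log m,
$$
so that $\epsilon T\to\tau$ as $\epsilon\to0$. The intervals of \emph{level} $n$ are the intervals $[jm^{-n},(j+1)m^{-n}]\subset[0,1]$, and those of level $1$ are called \emph{children}. For small $\epsilon$, Equation~\eqref{EqHeight} with $\kappa=\eta\tau/2$ reads
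\begin{equation}
\label{EqDrift}
\frac1m\sum_{J\text{ child}}\Phi(X_J)\leq\frac{\eta\tau}{2}\big(1+\Phi(X)\big)
\qquad\text{ for all }X\in\cM\setminus\cN.
\end{equation}

\subsection{Counting children}

\begin{lemma}
\label{LemChildren}
There is $C_1>0$, depending only on $c$, such that for small $\epsilon$ and $\Phi(X)\leq1$ the following holds.
\begin{enumerate}
\item At most $(1-2c\tau+C_1\eta\tau)m$ children meet $S(X,\epsilon,T)$.
\item At least $(1-2c\tau-C_1\eta\tau)m$ children $J$ satisfy both $\Phi(X_J)\leq1$ and
$$
a_tu_sX\in\cL(\epsilon,\eta)\qquad\text{ for all }s\in J\text{ and }0\leq t\leq T.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Set $T':=T-\frac12\log(1/\eta)$ and $\epsilon_\pm:=(1+\eta)^{\pm2}\epsilon$. If $s,s'$ lie in the same child and $t\leq T'$, then $a_tu_{s'}=u_ra_tu_s$ with $|r|\leq\eta$. Hence $\delta(a_tu_sX)$ and $\delta(a_tu_{s'}X)$ differ by a factor at most $(1+\eta)^2$. For small $\epsilon$ the products $\epsilon_-T'$ and $\epsilon_+T$ lie in $[\tau/2,2\tau]$ and equal $\tau+O(\eta\tau)$. By Proposition~\ref{PropBlock}, both $S(X,\epsilon_-,T')$ and $S(X,\epsilon_+,T)$ have measure $1-2c\tau+O(\eta\tau)$.

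A child which meets $S(X,\epsilon,T)$ is contained in $S(X,\epsilon_-,T')$. This proves Part (1).

The proportion of children meeting $S(X,\epsilon_+,T)$ is at least the measure of this set. By Equation~\eqref{EqDrift}, the proportion with $\Phi(X_J)>1$ is at most $\eta\tau$. Let $J$ meet $S(X,\epsilon_+,T)$ and satisfy $\Phi(X_J)\leq1$, and let $s\in J$. For $0\leq t\leq T'$ we have $\delta(a_tu_sX)\geq\epsilon$ by the first paragraph. For $T'\leq t\leq T$, the surface $a_tu_sX=a_{t-T}u_{s'}X_J$ lies in a compact set independent of $\epsilon$, on which $\delta\geq\sys^2\geq\epsilon$ for small $\epsilon$. Finally, for $0\leq t\leq T$ and small $\epsilon$,
$$
\sys(a_tu_sX)\geq\tfrac12e^{-T}\min_K\sys\geq e^{-\eta/\epsilon},
$$
because $\epsilon T\to\tau<\eta$. This proves Part (2).
\end{proof}

Set $\lambda_\pm:=1-2c\tau\pm(C_1+1)\eta\tau$. Since $\tau<\eta$ and $\epsilon T\to\tau$, for small $\eta$ and $\epsilon$ we have
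\begin{equation}
\label{EqRate}
\frac{\log\lambda_\pm}{\log m}=\frac{\log\lambda_\pm}{2T}=-\big(c+O(\eta)\big)\epsilon.
\end{equation}

\subsection{Upper bounds}

Consider the weight $W:=1+\Phi$. We claim that for every $X\in\cM\setminus\cN$
\begin{equation}
\label{EqWeighted}
\frac1m\sum_{J\cap S(X,\epsilon,T)\neq\emptyset}W(X_J)\leq\lambda_+\cdot W(X),
\end{equation}
where the sum is over children. If $\Phi(X)\leq1$, the left side is at most $\lambda_+$ by Part (1) of Lemma~\ref{LemChildren} and Equation~\eqref{EqDrift}. If $\Phi(X)>1$, then $W(X)>2$. In this case Equation~\eqref{EqDrift} bounds the left side by
$$
1+\frac{\eta\tau}{2}W(X)\leq\frac34W(X)\leq\lambda_+W(X).
$$
The claim is proved.

Let $N_n(X)$ be the number of intervals of level $n$ which meet $S(X,\epsilon,nT)$. By Equation~\eqref{EqRenormalization} we have $N_{n+1}(X)\leq\sum_JN_n(X_J)$, with $J$ as in Equation~\eqref{EqWeighted}. Since $N_0\leq W$, induction gives
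\begin{equation}
\label{EqCovering}
N_n(X)\leq(\lambda_+m)^n\cdot W(X).
\end{equation}
Thus $\bigcap_nS(X,\epsilon,nT)$ has dimension at most $1+\log\lambda_+/\log m$. By Equation~\eqref{EqRenormalization}, the set of $s\in\RR$ with $\delta(a_tu_sX)\geq\epsilon$ for all large $t$ is a countable union of affine images of such sets, taken at surfaces $X_J\in\cM\setminus\cN$. With Equation~\eqref{EqRate}, this gives the first inequality in Part (1).

Since $\nu$ is $u_s$-invariant, Equation~\eqref{EqCovering} also gives
$$
\nu\{X:\ \delta(a_tX)\geq\epsilon\text{ for }0\leq t\leq nT\}=\int|S(X,\epsilon,nT)|\,d\nu(X)\leq\lambda_+^n\int W\,d\nu.
$$
The last integral is finite by Lemma~\ref{LemHeight}. The first inequality in Part (2) follows, by monotonicity in the time.

\subsection{End of the proof of Theorem~\ref{ThmTechnical}}

Assume first $\Phi(X)\leq1$. Select $\lceil\lambda_-m\rceil$ children as in Part (2) of Lemma~\ref{LemChildren}. Each of them has $\Phi(X_J)\leq1$, so by Equation~\eqref{EqRenormalization} we can repeat the selection inside it, and so on. After $n$ steps we have a set of measure at least $\lambda_-^n$, whose points $s$ satisfy $a_tu_sX\in\cL(\epsilon,\eta)$ for $0\leq t\leq nT$. We have $\nu\{\Phi\leq1\}\geq1/2$, because $\int\Phi\,d\nu\leq\eta\tau/2$. Integrating over $X$ as above gives the second inequality in Part (2).

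The selected intervals define a Cantor set. Give equal mass to all selected intervals of the same level. The mass distribution principle shows that this Cantor set has dimension at least $1+\log\lambda_-/\log m$.

Now let $X\in\cM\setminus\cN$ be arbitrary. Lemma~\ref{LemHeight}, with $\kappa=b/F(X)$ and a fine enough subdivision, gives an interval $J$ with $F(X_J)\leq2b$, hence $\Phi(X_J)\leq1$. Transport the Cantor set of $X_J$ into $J$ by Equation~\eqref{EqRenormalization}. This gives the second inequality in Part (1), and Theorem~\ref{ThmTechnical} is proved. \qed

\section{Thick geodesics in moduli space: proof of Theorem~\ref{ThmModuli}}
\label{SecModuli}

Let $\cP\subset\cQ_g$ be the principal stratum and $\mu$ its Masur-Veech probability measure. Set $h:=6g-6$, the complex dimension of the cone over $\cP$. The cones over the other strata have complex dimension at most $h-1$. The measure $\mu$ is ergodic, so its image under $q\mapsto X(q)$ is $\nu_\cM$ for some $\cM$. By Lemma~\ref{LemArea} below, $c^{cyl}(\cM)=c_{\rm area}=\pi\Theta_g$.

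Fix $\eta>0$. Combine Equation~\eqref{EqSandwich} with Theorem~\ref{ThmTechnical}, applied with a smaller error. For $\epsilon$ small enough we get
\begin{equation}
\label{EqEscapeUpper}
\mu\{q:\ \ell(a_tq)\geq\epsilon\text{ for }0\leq t\leq T\}\leq Ce^{-2(\Theta_g-\eta)\epsilon T},
\end{equation}
and there is a compact set $L\subset\cP\cap\{\ell\geq\epsilon\}$ with
\begin{equation}
\label{EqEscapeLower}
\mu\{q:\ a_tq\in L\text{ for }0\leq t\leq T\}\geq C^{-1}e^{-2(\Theta_g+\eta)\epsilon T}.
\end{equation}

In this section we replace the mapping class group by a torsion-free subgroup of finite index. Strata become manifolds, while dimensions, topological entropy and the two estimates above do not change.

\subsection{Piecewise affine maps}

The tangent space to the cone over a stratum is the complexification of a real vector space with a lattice, and the flat connection preserves this structure. Fix a continuous norm on the tangent spaces. For a small tangent vector $w$ at $q$, let $q+w$ be the nearby differential whose periods are shifted by $w$. Let $d_T$ be the Teichm\"uller distance between underlying marked Riemann surfaces.

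\begin{lemma}
\label{LemAffine}
For $q$ in a compact subset of the cone over a stratum and $w$ small, the distance $d_T\big(a_tq,a_t(q+w)\big)$ is:
\begin{enumerate}
\item $O(e^{2|t|}\|w\|)$, as long as $e^{2|t|}\|w\|$ is small;
\item $O(\|w\|)$ for all $t\geq0$, if $\re w$ is a multiple of the real part of the periods of $q$;
\item $O(\|w\|)$ for all $t\leq0$, if $w$ is real.
\end{enumerate}
In each case there is a piecewise affine homeomorphism, preserving singularities, whose derivative differs from the identity by the same order.
\end{lemma}

\begin{proof}
Cover the compact set by finitely many charts, in each of which a triangulation by saddle connections persists. The map $q\to q+w$ which is affine on each triangle has derivative ${\rm Id}+E$ with $\|E\|=O(\|w\|)$. The first row of $E$ is determined by $\re w$ and the second by $\im w$. As a map $a_tq\to a_t(q+w)$ it has derivative ${\rm Id}+a_tEa_{-t}$. This gives (1). The matrix $E$ is lower triangular in case (2) and upper triangular in case (3), so the conjugation does not expand it.
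\end{proof}

\subsection{Proof of Equation~\eqref{EqDimModuli}}

Let $\cN$ be the exceptional set used above. The set of $q\in\cP$ with $X(q)\notin\cN$ is open and has full measure. Take in it a small transversal $\Sigma$ to the flow $u_s$, so that $\dim\Sigma=12g-14$ and $(q,s)\mapsto u_sq$ is a local diffeomorphism from $\Sigma\times\RR$ to $\cP$. By Part (1) of Theorem~\ref{ThmTechnical} and Equation~\eqref{EqSandwich}, the preimage of $\thick_g(\epsilon)$ meets every line $\{q\}\times\RR$ in dimension at least $1-(\Theta_g+\eta)\epsilon$. The slicing inequality (2.10.25 in \cite{Federer}) gives
$$
\dim_H\big(\thick_g(\epsilon)\big)\geq12g-13-(\Theta_g+\eta)\epsilon.
$$

For the upper bound we can ignore the other strata, whose codimension is at least $2$. Let $Z$ be the set of $q\in\cP$ with $\ell(a_tq)\geq(1-\eta)\epsilon$ for all $t\geq0$. Then $\thick_g(\epsilon)\cap\cP\subset\bigcup_na_{-n}Z$. Let $K$ be a compact subset of a chart of $\cP$. By Part (1) of Lemma~\ref{LemAffine} and Wolpert's inequality there is $r>0$ such that, for every $T\geq0$, all $q'$ in the $re^{-2T}$-neighbourhood of $Z\cap K$ satisfy
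$$
\ell(a_tq')\geq(1-2\eta)\epsilon\qquad\text{ for }0\leq t\leq T.
$$
By Equation~\eqref{EqEscapeUpper} this neighbourhood has volume at most a constant times $(e^{-2T})^\gamma$, where $\gamma:=(\Theta_g-\eta)(1-2\eta)\epsilon$. Hence $Z\cap K$ has upper box dimension at most $12g-13-\gamma$. Since $\eta$ is arbitrary, Equation~\eqref{EqDimModuli} follows.

\subsection{Proof of Equation~\eqref{EqDimBoundary}}

Here we work with marked differentials. Let $\Pi(q)$ be the projective class of the vertical foliation of $q$. Let $\cP'$ be the set of $q\in\cP$ with no vertical saddle connection. Its complement has dimension at most $12g-14$. The vertical foliation of any $q\notin\cP'$ is carried by a non-maximal train track, so these foliations form a set of dimension at most $6g-8$ in Thurston's sphere. Both sets can be ignored.

Near a point of $\cP'$, the horizontal widths of the edges of a triangulation are the weights on a maximal train track. In these coordinates $\Pi$ sends $q$ to the projective class of its real periods, so it is a submersion with fibers of dimension $h$. Cover $\cP'$ by countably many boxes $U\simeq U_1\times U_2$ on which $\Pi$ is the first projection. Part (2) of Lemma~\ref{LemAffine} applies to two points in the same fiber. So if the boxes are small enough,
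$$
\thick_g(\epsilon)\cap U\ \subset\ \Pi\big(\thick_g(\epsilon)\cap U\big)\times U_2\ \subset\ \thick_g\big((1-\eta)\epsilon\big).
$$
The middle set has dimension $\dim_H\Pi\big(\thick_g(\epsilon)\cap U\big)+h$. Take the supremum over $U$ and apply Equation~\eqref{EqDimModuli}. Equation~\eqref{EqDimBoundary} follows.

\subsection{Proof of Equation~\eqref{EqEntropy}}

By Teichm\"uller's theorem, $\max_{0\leq t\leq1}d_T(a_tq,a_tq')$ is a distance on marked differentials of area one which induces the usual topology. Let $d$ be the quotient distance on $\cQ_g$, and set $d_n(q,q'):=\max_{0\leq t\leq n}d(a_tq,a_tq')$.

\begin{lemma}
\label{LemBowen}
Let $K$ be a compact subset of a stratum whose cone has complex dimension $h'$, and let $r>0$ be small. Let $B_n(q)$ be the set of $q'$ in this stratum with $d_n(q,q')\leq r$. There is $C>1$ such that the Masur-Veech measure of $B_n(q)$ is:
\begin{enumerate}
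\item at least $C^{-1}e^{-h'n}$, if $q\in K$ and $a_nq\in K$;
\item at most $Ce^{-hn}$, if the stratum is $\cP$ and $a_tq\in K$ for $0\leq t\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute Lebesgue volume in the cone, in a fixed thin shell around area one. Rescaling a differential does not change its Riemann surface.

For Part (1), fix $r'>0$ much smaller than $r$. Take a real vector $w_1$ at $q$ with $\|w_1\|<r'$ and set $q_1:=q+iw_1$. By Lemma~\ref{LemAffine}, $a_nq_1$ lies in a fixed compact subset of the cone. Take a real vector $w_2$ at $a_nq_1$ with $\|w_2\|<r'$ and set $q_2:=a_{-n}(a_nq_1+w_2)$. Lemma~\ref{LemAffine} gives $d_T(a_tq,a_tq_2)=O(r')$ for $0\leq t\leq n+1$, so $q_2$ rescales to a point of $B_n(q)$. The periods of $q_2$ differ from those of $q$ by $w=e^{-n}w_2+iw_1$, where $w_2$ is transported by the flat connection. The piecewise affine map $q\to q_2$ has derivative ${\rm Id}+O(r')$, so $\|w\|=O(r')$. This remains true as $w_2$ is scaled down to $0$, so $q_2=q+w$ in the chart at $q$. For each $w_1$ the vector $e^{-n}w_2$ fills a set of volume comparable to $e^{-h'n}$, because the connection preserves the lattice. Part (1) follows from Fubini's theorem.

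For Part (2), recall that $\cP$ is open. So for $q'\in B_n(q)$, and for its multiples by scalars close to $1$, we can write $a_tq'=a_tq+w(t)$ with $w(t)$ small for $0\leq t\leq n$. By continuity $w(t)=e^t\re w(0)+ie^{-t}\im w(0)$. Thus $\im w(0)$ lies in the unit ball at $q$, and $e^n\re w(0)$ lies in the unit ball at $a_nq$. The set of such $w(0)$ has volume at most $Ce^{-hn}$.
\end{proof}

\emph{Upper bound.} Let $\omega$ be an ergodic $a_1$-invariant probability measure on the compact set $\cK_g(\epsilon)$. It gives full mass to one stratum. Take a compact subset $K$ of this stratum with $\omega(K)>3/4$. The set $\cK_g(\epsilon)\cap K\cap a_{-n}K$ has mass more than $1/2$. Let $E_n$ be a maximal $3r$-separated subset of it for $d_n$. Katok's entropy formula (Theorem~1.1 in \cite{Katok}) gives
$$
h_\omega(a_1)\leq\limsup_{r\to0}\ \limsup_{n\to\infty}\frac1n\log\sharp E_n.
$$
The sets $B_n(q)$ with $q\in E_n$ are disjoint. If the stratum is not $\cP$, then Part (1) of Lemma~\ref{LemBowen} and the finiteness of its volume give $\sharp E_n\leq Ce^{(h-1)n}$. If the stratum is $\cP$, every $q'\in B_n(q)$ satisfies $\ell(a_tq')\geq e^{-2r}\epsilon$ for $0\leq t\leq n$. Then Equation~\eqref{EqEscapeUpper} gives
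$$
\sharp E_n\leq C\exp\Big(\big(h-2(\Theta_g-\eta)e^{-2r}\epsilon\big)n\Big).
$$
In both cases $h_\omega(a_1)\leq h-2(\Theta_g-\eta)\epsilon$ for small $\epsilon$. The variational principle gives the same bound for $h_{top}$.

\smallskip
\emph{Lower bound.} By Part (2) of Lemma~\ref{LemBowen} with $K=L$, the set in Equation~\eqref{EqEscapeLower} with $T=n$ contains an $r$-separated set for $d_n$ with at least
$$
C^{-1}\exp\Big(\big(h-2(\Theta_g+\eta)\epsilon\big)n\Big)
$$
points. Fix $k$ and cover $\cK_g(\epsilon)$ by the least number $N_k$ of open $d_k$-balls of radius $r/2$. The set $\{\ell\geq\epsilon\}$ is compact in $\cQ_g$. So there is $n_0$ such that every orbit segment in this set lies in the union of the balls, except possibly during its first and last $n_0$ units of time. Recording a ball every $k$ units of time, we see that our separated set has at most $C_kN_k^{n/k}$ points. Hence $k^{-1}\log N_k\geq h-2(\Theta_g+\eta)\epsilon$ for all $k$, and the same bound holds for $h_{top}$. Theorem~\ref{ThmModuli} is proved. \qed

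\appendix

\section{The constant of the principal stratum}
\label{AppConstant}

The first half of the next proof is a simple case of the analysis of parallel saddle connections by Masur and Zorich \cite{MZ}.

\begin{lemma}
\label{LemArea}
Let $\nu_\cM$ be the image of the Masur-Veech measure $\mu$ of $\cP$ under $q\mapsto X(q)$. Then $c^{cyl}(\cM)=c_{\rm area}$.
\end{lemma}

\begin{proof}
We first show that almost no $q\in\cP$ has two parallel cylinders. Local coordinates on the cone over $\cP$ are given by the whole anti-invariant cohomology $H^1_-(\widehat S,\CC)$ of the double cover $\widehat S$. So for almost every $q$, two integral anti-invariant homology classes with parallel periods are linearly dependent.

Let $\gamma_1,\gamma_2$ be the oriented core curves of distinct parallel cylinders. They are disjoint. Each has two lifts $\gamma_i',\gamma_i''$, and the cycles $\widehat\gamma_i:=\gamma_i'-\gamma_i''$ are anti-invariant with parallel periods. Every component of the complement of $\gamma_1\cup\gamma_2$ contains a zero of $q$, which is a branch point. So its preimage is connected and invariant under the deck involution. A null-homologous cycle $x_1\widehat\gamma_1+x_2\widehat\gamma_2$ is the boundary of a combination of these preimages. It is therefore both invariant and anti-invariant as a chain, which forces $x_1=x_2=0$. Hence the two classes are independent, and this can occur only on a null set.

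Now consider the $\mu$-mean of the counting measure of the pairs $\big(\area(C),\pm\hol(C)\big)$, where $C$ runs over all cylinders of $q$. It is a measure on $(0,1]\times(\RR^2\setminus\{0\})$, finite on bounded sets by (F1), and invariant under $\sltwor$ in the second variable. So it is the product of a finite measure $\xi$ and of Lebesgue measure. By the first part, the mean number of vectors of $V^{cyl}$ of norm at most $R$ is the mass of $\{(x,v):|v|\leq R\sqrt x\}$. This gives
$$
2c^{cyl}(\cM)\cdot\pi R^2=\pi R^2\int x\,d\xi(x).
$$
The right side is also the integral of $x$ over $\{|v|\leq R\}$. That is twice the mean total area of the cylinders of circumference at most $R$, namely $2c_{\rm area}\cdot\pi R^2$.
\end{proof}

\end{document}
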